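\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defs}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rd}{\mathrm d}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\tV}{\widetilde V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}

\title[Regularization by scale-invariant additive noise]{Regularization by scale-invariant additive noise for Leray solutions of the Navier-Stokes equations}
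\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Leray solutions of the Navier-Stokes equations can be non-unique when the force or the initial datum has a scale-invariant singularity. We prove that an additive, white-in-time noise with the same scaling restores uniqueness in law. This holds for axisymmetric swirl-free flows in three dimensions, the class containing the example of Albritton, Bru\'e and Colombo, and for all Leray solutions of the two-dimensional equations with dissipation of any order less than two. The force and the datum may be arbitrarily large, while the noise may have finite rank and arbitrarily small amplitude. The law is stable under $L^2$ perturbations of the datum. For three-dimensional flows without symmetry, we obtain a weak-strong uniqueness principle at the scale-invariant endpoint, where its deterministic counterpart is false.
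\end{abstract}

\maketitle

\section{Introduction}

When a differential equation has several solutions with the same data, one may hope that a small random force will single out one probability law on its trajectories. For ordinary differential equations with rough coefficients, additive white noise often has this effect. Whether additive noise can give uniqueness, even in law, for Leray solutions of the Navier-Stokes equations is a long-standing question; see \cite{Fl} and the discussion in \cite{BJLZ}.

The question has become concrete, because deterministic uniqueness is now known to fail. Following the program of Jia and \v Sver\'ak \cite{JS}, Albritton, Bru\'e and Colombo \cite{ABC} constructed two Leray solutions starting from rest under one self-similar force. Unforced examples, with data of size $1/|x|$, were then obtained with computer assistance in \cite{HWY} and in \cite{IJP,CIJP}. The solutions in \cite{ABC} and \cite{CIJP} are axisymmetric without swirl. For the two-dimensional equations with fractional dissipation, see \cite{AC,MS}.

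Several results are known for the stochastic equations. Nondegenerate additive noise gives Markov selections with the strong Feller property \cite{DD,FR}, but not uniqueness. With a smooth time-homogeneous noise and a force adapted to it, the construction of \cite{ABC} survives, and joint uniqueness in law fails \cite{BJLZ,HZZ}. Transport noise delays blow-up \cite{FL}, and rough transport noise gives uniqueness in law for several planar models, including the hypodissipative Navier-Stokes equations \cite{CM,GL}. For additive noise, Chen \cite{Ch} recently obtained, with high probability, global solutions that are unique in a critical class of mild solutions. The noise there is strong, and is built from the datum so as to cancel its linear evolution. To our knowledge, no additive noise has been shown to give uniqueness in law among Leray solutions in a setting where deterministic uniqueness fails.

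In three dimensions, the equation we study is
\begin{equation}\label{intro}
\rd u+(u\cdot\nabla u-\Delta u+\nabla\pi)\,\rd t=\frac1{t^{3/2}}F\Big(\log t,\frac x{\sqrt t}\Big)\rd t+\frac1t\sum_k b_k\,e_k\Big(\frac x{\sqrt t}\Big)\rd W_k ,
\end{equation}
with $\nabla\cdot u=0$ and $|u(0,x)|\le K/|x|$. The profiles $e_k$ form an arbitrary smooth orthonormal basis, unrelated to the data. The noise respects the Navier-Stokes scaling, and the mean kinetic energy it injects up to time $t$ is $\sqrt t\sum_k b_k^2$.

Our main result is Theorem \ref{main}. For axisymmetric swirl-free flows, whatever the size of $F$ and $K$, there is an $N_0$ such that all Leray solutions of \eqref{intro} have the same law as soon as $b_1,\dots,b_{N_0}$ are nonzero. Such a solution exists, and its law is stable under perturbations of the datum in $L^2$. The same holds in two dimensions, with no symmetry assumption, for dissipation of any order $\alpha\in(0,2)$. Our second result, Theorem \ref{second}, concerns general three-dimensional flows. If every mode is forced and one solution obeys a scale-invariant enstrophy bound in the mean, then every Leray solution has its law.

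The mechanism is as follows. In similarity variables the initial time is sent to $-\infty$, and the non-unique solutions above are distinct trajectories issuing from there. The noise becomes stationary, and the supercriticality of the energy becomes a linear damping. Uniqueness in law therefore amounts to loss of memory for a damped, randomly forced system.

We prove this loss of memory by nudging a smooth solution towards the given Leray solution on finitely many modes, as in \cite{FP,AOT}, and removing the feedback by Girsanov's theorem. This is the asymptotic, or generalized, coupling method of \cite{Ha,GMR,BKS}. It was applied to fractional dissipation in \cite{CGV}, and coupling was carried out for the damped equations on the whole plane in \cite{NZ}. It was used for weak uniqueness of other equations in \cite{KS,BM}. One difficulty here is that a Leray solution need not be Markov, regular, or a function of the noise. We deal with this by a martingale argument (Proposition \ref{compare}) which uses only its equation and its energy inequality. The expectation that statistics can be unique when trajectories are not is familiar from the theory of spontaneous stochasticity; see, e.g., \cite{MM}.

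The limits of the result should be stated. Our noise is not stationary in physical time, and it is centered at the singular point. We do not prove pathwise uniqueness. The unconditional three-dimensional statement concerns solutions within the symmetry class. The question for a time-homogeneous noise and arbitrary data of finite energy is not settled here.

\section{Preliminaries}

In this section we fix the notation, define Leray solutions, and pass to similarity variables.

\subsection{The equations and the noise}

We work on $\R^d$ in one of three settings.
\begin{enumerate}[(I)]
\item $d=3$, $\alpha=2$, and $H$ is the space of axisymmetric, swirl-free, divergence-free fields in $L^2$.
\item $d=2$, $0<\alpha<2$, and $H$ is the space of all divergence-free fields in $L^2$.
\item $d=3$, $\alpha=2$, and $H$ is the space of all divergence-free fields in $L^2$.
\end{enumerate}
A statement applies to all three unless otherwise specified. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $\|\cdot\|_p$ for the norm of $L^p$. Let $\Lambda=(-\Delta)^{1/2}$, let $B(u,v)$ be the Leray projection of $u\cdot\nabla v$, and let $\mV=H\cap\bigcap_mH^m(\R^d)$. We take $p=2$ if $d=3$, and fix an even integer $p>\max\{2,2/\alpha\}$ if $d=2$. Thus $\alpha p>d$. Set
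\[
(S_tU)(x)=t^{\frac1\alpha-1}U(t^{-\frac1\alpha}x),\qquad \kappa=\frac{d+2}{2\alpha}-1>0,
\]
so that $\|S_tU\|=t^\kappa\|U\|$.

Fix an orthonormal basis $\{e_k\}\subset\mV$ of $H$, and let $\Pi_N$ be the projection onto the span of $e_1,\dots,e_N$. Fix also numbers $\bar b_k>0$ with $\sum_k\bar b_k^2\|e_k\|_{H^m}^2<\infty$ for every $m$. Given amplitudes $|b_k|\le\bar b_k$ and independent Brownian motions $W_k$, we consider
\begin{equation}\label{nse}
\rd u+[\Lambda^\alpha u+B(u,u)]\,\rd t=f\,\rd t+\sum_kg_k\,\rd W_k,
\end{equation}
where $f(t)=t^{-1}S_tF(\log t)$ and $g_k(t)=b_kt^{-1/2}S_te_k$. The force and the datum $u_0\in H$ are deterministic, and the following hypotheses are in force throughout.
\begin{itemize}
\item[(H1)] $F\in C(\R;\mV)$ takes values in a set $\mK$ which is compact in $H$ and bounded in $H^2$.
\item[(H2)] Either $u_0=0$, or $\alpha>d/2$ and $u_0\in C^1(\R^d\setminus\{0\})$ satisfies
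\[
|u_0(x)|+|x||\nabla u_0(x)|\le K|x|^{1-\alpha}.
\]
\end{itemize}
Note that $\|f(t)\|\le Ct^{\kappa-1}$ and $\sum_k\|g_k(t)\|^2\le Ct^{2\kappa-1}$ are integrable at $t=0$. Here and below, $C$ and $c$ are positive constants that may depend on $d,\alpha,p,\{e_k\},\{\bar b_k\},\mK$ and $K$, but not on $\{b_k\}$ or on time. We fix a radial function $0\le\chi\in C_c^\infty(\{|x|<1\})$ of integral one, and set $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$.

\subsection{Leray solutions}

All filtrations satisfy the usual conditions.

\begin{defs}
Let $I\subset[0,\infty)$ be a closed interval. A \textbf{Leray solution} on $I$ consists of a filtered probability space, independent Brownian motions $W_k$ on it, and an adapted process $u$ with paths in $C_w(I;H)\cap L^2_{\rm loc}(I;H^{\alpha/2})$, such that:
\begin{enumerate}[(i)]
\item the integral form of \eqref{nse} holds in $H^{-3}$;
\item there is a set $\mG\subset I$ of full measure, containing $\min I$, such that for each $s\in\mG$, almost surely, for all $t\ge s$,
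\begin{multline}\label{energy}
\|u(t)\|^2+2\int_s^t\|\Lambda^{\alpha/2}u\|^2\\
\le\|u(s)\|^2+\int_s^t\Big[2(f,u)+\sum_k\|g_k\|^2\Big]+2\sum_k\int_s^t(u,g_k)\,\rd W_k.
\end{multline}
\end{enumerate}
A \textbf{smooth solution} is an adapted solution with continuous paths in $\mV$.
\end{defs}

For $b=0$, this is the usual notion of a Leray solution with the strong energy inequality. The law of a Leray solution means the family of its finite-dimensional distributions. Smooth solutions satisfy \eqref{energy} with equality.

We recall the local theory. On compact subintervals of $(0,\infty)$ the process $\sum_k\int g_k\,\rd W_k$ is continuous in $\mV$. Subtracting it reduces \eqref{nse}, path by path, to an equation covered by the classical energy method \cite{MB}. Hence every datum in $\mV$, given at a positive time, generates a unique maximal smooth solution. It is a measurable function of the datum and of the subsequent increments of the $W_k$, and it continues as long as $\|v\|+\|\nabla v\|_p$ stays bounded. For $d=3$ this is Leray's criterion. For $d=2$ that quantity controls $\|v\|_\infty$, so the maximum principle bounds the vorticity and the Beale-Kato-Majda criterion applies.

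\begin{lem}\label{relative}
Let $u$ be a Leray solution and $0<s\in\mG$. Let $v$ be a smooth solution on a stochastic interval $[s,\zeta)$, with the same $W_k$ and with $f$ replaced by $f+h$, where $h$ is adapted and continuous in $\mV$. Set $\delta=u-v$. Almost surely, for every locally integrable $\lambda$ such that
\[
-\|\Lambda^{\alpha/2}\delta\|^2-(\delta\cdot\nabla v,\delta)-(h,\delta)\le\lambda\|\delta\|^2\quad\text{a.e.},
\]
we have $\|\delta(t)\|\le\|\delta(s)\|\exp\int_s^t\lambda$ on $[s,\zeta)$.
\end{lem}

\begin{proof}
Let $\mathcal E(t)$ be the left side of \eqref{energy} minus the right side. Since $u$ and $v$ are continuous semimartingales in $H^{-3}$ and $H^3$, It\^o's formula applies to $(u,v)$ and to $\|v\|^2$. In $\|u\|^2-2(u,v)+\|v\|^2$ the stochastic integrals and the It\^o corrections cancel, leaving
\[
\|\delta(t)\|^2=\|\delta(s)\|^2+\mathcal E(t)-2\int_s^t\big[\|\Lambda^{\alpha/2}\delta\|^2+(\delta\cdot\nabla v,\delta)+(h,\delta)\big].
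\]
By Fubini's theorem, almost surely there is a set $\mG'\ni s$ of full measure such that $\mathcal E(t)\le\mathcal E(s')$ for $s'\in\mG'$ and $t\ge s'$. The function $\mathcal E^*(t)=\inf\{\mathcal E(s'):s'\in\mG'\cap[s,t]\}$ is non-increasing, majorizes $\mathcal E$, and equals it on $\mG'$. Thus $y=\|\delta\|^2+\mathcal E^*-\mathcal E$ majorizes $\|\delta\|^2$, equals it on $\mG'$, and satisfies $\rd y\le2\lambda y\,\rd t$ in the sense of measures. Gronwall's inequality gives the claim.
\end{proof}

\subsection{Similarity variables}

Let $\tau=\log t$, $\xi=t^{-1/\alpha}x$ and $U(\tau)=S_t^{-1}u(t)$. The processes defined by $\rd\beta_k(\tau)=t^{-1/2}\rd W_k(t)$ have the increments of independent Brownian motions in $\tau$, and \eqref{nse} becomes
\begin{equation}\label{sim}
\rd U+[\mL U+\Lambda^\alpha U+B(U,U)]\,\rd\tau=F\,\rd\tau+\sum_kb_ke_k\,\rd\beta_k ,
\end{equation}
where $\mL=(\frac1\alpha-1)-\frac1\alpha\xi\cdot\nabla$. Note that $(\mL U,U)=\kappa\|U\|^2$. In the computations below, $\mL$ only records the differentiation of scaling factors. Each computation can be done in physical variables, so no decay of $\xi\cdot\nabla U$ is needed.

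From now on the filtration $\mF_\tau$ is indexed by $\tau$, and we call $T$ \emph{admissible} for $U$ if $e^T\in\mG$. We measure solutions from a deterministic background, which is constructed in the Appendix.

\begin{lem}\label{background}
There is $a\in C^1((0,\infty);\mV)$ such that $A(\tau)=S_t^{-1}a(t)$ satisfies, for all $\tau\in\R$, $\|\nabla A\|_\infty\le\kappa/4$ and
\[
\|A\|_\infty+\|\nabla A\|_p+\|\nabla A\|_{H^1}+\|\Lambda^\alpha A\|+\|B(A,A)\|+\|A-S_t^{-1}u_0\|\le C.
\]
Moreover, $G=F-\partial_\tau A-\mL A-\Lambda^\alpha A-B(A,A)$ takes values in a compact subset of $H$ that depends on the data only through $\mK$ and $K$.
\end{lem}

\begin{lem}\label{apriori}
Every Leray solution with a deterministic datum $u(0)=u_0'\in H$ satisfies
\[
\E\|U(\tau)-A(\tau)\|^2\le C\big(1+e^{-2\kappa\tau}\|u_0'-u_0\|^2\big).
\]
\end{lem}

\begin{proof}
Fix $t=e^\tau$ and let $w(s)=u(s)-a(t)$ for $0\le s\le t$. Test \eqref{nse} with the fixed field $a(t)$ and use \eqref{energy} from time $0$. This gives
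\[
\|w(s)\|^2\le\|w(0)\|^2+\int_0^s\Big[2\|\nabla a(t)\|_\infty\|w\|^2+2h\|w\|+\sum_k\|g_k\|^2\Big]+\mM_s,
\]
where $\mM$ is a local martingale and $h(s)=\|f(s)\|+\|\Lambda^\alpha a(t)\|+\|B(a(t),a(t))\|$. By Lemma \ref{background},
\[
t\|\nabla a(t)\|_\infty\le\kappa/4,\qquad\int_0^th\le Ct^\kappa,\qquad\|w(0)\|\le\|u_0'-u_0\|+Ct^\kappa.
\]
Using $2\|w\|\le t^\kappa+t^{-\kappa}\|w\|^2$, localization and Gronwall's inequality, we obtain $\E\|w(t)\|^2\le C(t^{2\kappa}+\|u_0'-u_0\|^2)$.
\end{proof}

\section{The Nudged Equation}

In this section we show that feedback on finitely many modes makes a smooth solution of \eqref{sim} track any Leray solution, at a bounded cost.

\subsection{The growth rate of perturbations}

For $Z\in\mV$ and $N\ge1$, let $\gamma_N(Z)$ be the least $\gamma\ge0$ such that
\begin{equation}\label{gamma}
|(\delta\cdot\nabla Z,\delta)|\le\|\Lambda^{\alpha/2}\delta\|^2+N\|\Pi_N\delta\|^2+\gamma\|\delta\|^2\quad\forall\delta\in H\cap H^{\alpha/2}.
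\end{equation}
It is lower semicontinuous in $Z$ and non-increasing in $N$.

\begin{lem}\label{static}
Let $q=\alpha p/(\alpha p-d)$.
\begin{enumerate}[(i)]
\item $\gamma_N(Z)\le C\|\nabla Z\|_p^q$ for all $N$.
\item For all $M,\eta>0$ there is $\eta'>0$ with the following property. For every $R>0$ there is $N$ such that $\gamma_N(Z)\le\eta$ whenever
\[
\|Z\|+\|\nabla Z\|_p\le M\quad\text{and}\quad\int_{|\xi|>R}|Z|^2\le\eta'.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $p'$ be the conjugate exponent of $p$, so that $\|\delta\|_{2p'}\le C\|\Lambda^{d/2p}\delta\|$. Since $d/2p<\alpha/2$, item (i) follows from $|(\delta\cdot\nabla Z,\delta)|\le\|\nabla Z\|_p\|\delta\|_{2p'}^2$ by interpolation and Young's inequality.

For (ii), assume $\eta\le1$ and write $\|\delta\|_*^2=\|\delta\|^2+\|\Lambda^{\alpha/2}\delta\|^2$. With $\theta=\alpha/2-d/2p\in(0,1)$, we have $\|\delta(\cdot+h)-\delta\|_{2p'}\le C|h|^\theta\|\delta\|_*$. Moving the mollifier onto $\delta\otimes\delta$, we obtain
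\[
|(\delta\cdot\nabla(Z-\chi_\ell*Z),\delta)|\le M\|\delta\otimes\delta-\chi_\ell*(\delta\otimes\delta)\|_{p'}\le CM\ell^\theta\|\delta\|_*^2.
\]
Fix $\ell\le1$ with $CM\ell^\theta\le\eta/3$. The field $\nabla\chi_\ell*Z$ is bounded by $C_\ell M$ everywhere, and by $C_\ell\sqrt{\eta'}$ outside the ball $\mathcal B=\{|\xi|\le R+1\}$. Choose $\eta'$ with $C_\ell\sqrt{\eta'}=\eta/3$. Then
\[
|(\delta\cdot\nabla Z,\delta)|\le\tfrac23\eta\|\delta\|_*^2+C_\ell M\|\delta\|^2_{L^2(\mathcal B)}.
\]
It remains to show that for each $\eps>0$ there is $n$ such that
\[
\|\delta\|_{L^2(\mathcal B)}^2\le\eps\|\delta\|_*^2+n\|\Pi_n\delta\|^2\quad\forall\delta\in H\cap H^{\alpha/2}.
\]
Otherwise there are $\delta_n$ with $\|\delta_n\|_{L^2(\mathcal B)}=1$ and $\eps\|\delta_n\|_*^2+n\|\Pi_n\delta_n\|^2<1$. Every weak limit point is orthogonal to all the $e_k$, so $\delta_n\rightharpoonup0$ in $H^{\alpha/2}$. This contradicts Rellich's theorem.
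\end{proof}

\subsection{Estimates for smooth solutions}

Let $V$ be a smooth solution of \eqref{sim}. Then $Z=V-A$ satisfies
\begin{equation}\label{Z}
\rd Z+[\mL Z+\Lambda^\alpha Z+B(V,Z)+B(Z,A)]\,\rd\tau=G\,\rd\tau+\sum_kb_ke_k\,\rd\beta_k.
\end{equation}
Fix a smooth non-decreasing function $\varphi$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Set $\varphi_R(\xi)=\varphi(|\xi|/R)$ and
\[
E=\|Z\|^2,\qquad\mT_R=\int\varphi_R|Z|^2.
\]
The letter $\mM$ denotes a continuous local martingale, which may change from line to line.

\begin{lem}\label{tails}
There are constants $\eps_R$, tending to $0$ as $R\to\infty$, such that
\begin{align}
\rd E+\big(\kappa E+2\|\Lambda^{\alpha/2}Z\|^2\big)\rd\tau&\le C\,\rd\tau+\rd\mM,\label{E}\\
\rd\mT_R+\kappa\mT_R\,\rd\tau&\le\eps_R\big(1+E+\|Z\|_3^3\big)\rd\tau+\rd\mM.\label{T}
\end{align}
In both lines, $\rd\langle\mM\rangle\le CE\,\rd\tau$.
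\end{lem}

\begin{proof}
Inequality \eqref{E} follows from It\^o's formula, because
\[
2|(Z\cdot\nabla A,Z)|\le\kappa E/2,\qquad2|(G,Z)|\le\kappa E/2+C.
\]
For \eqref{T}, we pair \eqref{Z} with $2\varphi_RZ$. Since $\xi\cdot\nabla\varphi_R\ge0$, we have $2(\mL Z,\varphi_RZ)\ge2\kappa\mT_R$. The pointwise inequality $2Z\cdot\Lambda^\alpha Z\ge\Lambda^\alpha|Z|^2$ of \cite{CC} gives $2(\Lambda^\alpha Z,\varphi_RZ)\ge-CR^{-\alpha}E$. Next,
\[
B(V,Z)+B(Z,A)=V\cdot\nabla Z+Z\cdot\nabla A+\nabla\pi,\qquad-\Delta\pi=\partial_i\partial_j(Z_iZ_j+2A_iZ_j).
\]
By the Calder\'on-Zygmund theorem, $\pi=\pi_1+\pi_2$ with $\|\pi_1\|_{3/2}\le C\|Z\|_3^2$ and $\|\pi_2\|\le C\|Z\|$. After integration by parts, the transport and pressure terms are therefore at most $CR^{-1}(E+\|Z\|_3^3)$. The terms with $Z\cdot\nabla A$ and $G$, together with the It\^o correction, are at most
\[
\kappa\mT_R+\frac2\kappa\int\varphi_R|G|^2+\sum_k\bar b_k^2\int\varphi_R|e_k|^2.
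\]
The last two terms tend to zero as $R\to\infty$, uniformly in $\tau$, because $G$ ranges in a compact set.
\end{proof}

We call a continuous semimartingale $X\ge1$ \emph{confined} if, for some $\theta>0$,
\[
\rd X+cX\,\rd\tau\le C\,\rd\tau+\rd\mM,\qquad\rd\langle X\rangle=\rd\langle\mM\rangle\le CX^{2-\theta}\rd\tau.
\]
By It\^o's formula and Young's inequality, $X^j$ is then confined for every $j\ge1$. For instance, $1+E$ is confined. In the next lemma, the three-dimensional estimate rests on the classical quantity $\omega^\theta/r$ of \cite{La,UY}.

\begin{lem}\label{lyap}
In settings {\rm(I)} and {\rm(II)} there is a confined process $X\ge\|Z\|+\|\nabla Z\|_p$, a function of $\tau$ and $V(\tau)$, such that $X\le C$ whenever $Z=0$.
\end{lem}

\begin{proof}
Let $\Omega=\curl V$. Since $\|\nabla Z\|_p\le C(1+\|\Omega\|_p)$, it suffices to control $\|Z\|$ and $\|\Omega\|_p$, and then multiply $X$ by a constant.

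\emph{Setting} (II). Let $Y=\|\Omega\|_p^p$. It\^o's formula for the vorticity equation gives
\[
\rd Y+p\mathcal D\,\rd\tau\le C(1+Y)\,\rd\tau+\rd\mM,\qquad\rd\langle\mM\rangle\le CY^{2-2/p}\rd\tau,
\]
where
\[
\mathcal D=\int\Omega^{p-1}\Lambda^\alpha\Omega\ge c\iint\frac{|\Omega(\xi)-\Omega(\xi')|^p}{|\xi-\xi'|^{2+\alpha}}\,\rd\xi\,\rd\xi'.
\]
Here we used the singular integral form of $\Lambda^\alpha$ and the inequality $(x-y)(x^{p-1}-y^{p-1})\ge c|x-y|^p$. Since $\chi_\ell(h)\le C\ell^\alpha|h|^{-2-\alpha}$, Jensen's inequality gives $\|\Omega-\chi_\ell*\Omega\|_p^p\le C\ell^\alpha\mathcal D$. Also, $\|\chi_\ell*\Omega\|_p\le C_\ell(1+\|Z\|)$. Taking $\ell$ small, we find
\[
\rd Y+Y\,\rd\tau\le C(1+E)^{p/2}\rd\tau+\rd\mM.
\]
As $(1+E)^{p/2}$ is confined, so is $X=Y+K_1(1+E)^{p/2}$ for a large constant $K_1$.

\emph{Setting} (I). In cylindrical coordinates, $\Omega=r\,\Xi\,e_\theta$, where $\Xi\in\bigcap_mH^m$ and $|\Xi|\le|\nabla\Omega|$. The scalar $\Xi$ is transported by $V$ and diffused by $\Delta+\frac2r\partial_r$, and $\int\Xi\,\frac2r\partial_r\Xi\le0$. Hence
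\[
\rd\|\Xi\|^2+2\|\nabla\Xi\|^2\rd\tau\le C(1+\|\Xi\|^2)\,\rd\tau+\rd\mM,\qquad\rd\langle\mM\rangle\le C\|\Xi\|^2\rd\tau.
\]
Integration by parts in $r$ gives
\[
\|\Xi\|^2=-\int r\,\Xi\,\partial_r\Xi\le\|\Omega\|\|\nabla\Xi\|\le(C+\|\nabla Z\|)\|\nabla\Xi\|.
\]
Therefore
\[
\rd\|\Xi\|^2+\|\Xi\|^2\rd\tau\le C(1+\|\nabla Z\|^2)\,\rd\tau+\rd\mM.
\]
By \eqref{E}, the process $X_1=1+\|\Xi\|^2+K_1E$ is confined for large $K_1$.

Without swirl, the vortex stretching term is $\int r^{-1}V^r|\Omega|^2$. Thus
\[
\rd\|\Omega\|^2+2\|\nabla\Omega\|^2\rd\tau\le\big[C(1+\|\Omega\|^2)+2\|V\|_6\|\Omega\|_3\|\Xi\|\big]\rd\tau+\rd\mM,
\]
with $\rd\langle\mM\rangle\le C\|\Omega\|^2\rd\tau$. We have
\[
\|\Omega\|^2\le C+2\|Z\|\|\Delta Z\|\le CX_1^{1/2}(1+\|\nabla\Omega\|),
\]
and so
\[
\|V\|_6\|\Omega\|_3\|\Xi\|\le C\|\Omega\|^{3/2}\|\nabla\Omega\|^{1/2}\|\Xi\|\le CX_1^{7/8}(1+\|\nabla\Omega\|)^{5/4}.
\]
Young's inequality yields $\rd\|\Omega\|^2+\|\Omega\|^2\rd\tau\le CX_1^3\,\rd\tau+\rd\mM$. Hence $X=\|\Omega\|^2+K_2X_1^3$ is confined for large $K_2$.

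In both settings, the bound at $Z=0$ follows from Lemma \ref{background}.
\end{proof}

Let $V^{T,y}$ be the maximal smooth solution with value $y$ at time $T$, and set $V^\sigma=V^{\sigma,A(\sigma)}$. In settings (I) and (II), Lemma \ref{lyap} and the usual stopping argument show that $V^\sigma$ is global and that, along it,
\begin{equation}\label{moments}
\sup_{\sigma\in\R}\,\sup_{\tau\ge\sigma}\E X(\tau)^j\le C_j\quad\forall j\ge1.
\end{equation}
Given $N$ and a final time $\tau_1$, define for $T\le\tau_1$
\[
\Theta_T(V)=\sup_{T\le\tau\le\tau_1}\Big[\int_T^\tau\gamma_N(V-A)-\frac\kappa4(\tau-T)\Big].
\]
We set $\Theta_T(V)=\infty$ if $V$ does not exist on all of $[T,\tau_1]$.

\begin{prop}\label{rate}
In settings {\rm(I)} and {\rm(II)} there is $N_0$, independent of $\{b_k\}$, such that for $N=N_0$,
\[
\P\big(\Theta_T(V^\sigma)>\mu\big)\le C/\mu\qquad\forall\,\sigma\le T\le\tau_1,\ \mu>0.
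\]
\end{prop}

\begin{proof}
Let $j=\max\{3,q+1\}$, so that $1+E+\|Z\|_3^3\le CX^j$. Given $M$ and $R$, take $\eta'=\eta'(M)$ and $N=N(M,R)$ from Lemma \ref{static} with $\eta=\kappa/16$. We distinguish the cases $X>M$; $X\le M$ and $\mT_R>\eta'$; and the remaining one. This gives
\[
\gamma_N(Z)\le\frac\kappa{16}+\frac CMX^j+\frac{CM^q}{\eta'}\mT_R.
\]
Write $\rd X^j+c_jX^j\rd\tau\le C_j\rd\tau+\rd\mM$, and set
\[
a_2=\frac{CM^q}{\kappa\eta'},\qquad a_1=\frac{C(M^{-1}+a_2\eps_R)}{c_j},\qquad\mathcal X=a_1X^j+a_2\mT_R.
\]
By \eqref{T},
\[
\rd\mathcal X+\gamma_N(Z)\,\rd\tau\le(\kappa/16+a_1C_j)\,\rd\tau+\rd\mM.
\]
Choose first $M$, and then $R$, so that $a_1C_j\le\kappa/16$. This fixes $N_0$. Since $\mathcal X\ge0$,
\[
\Theta_T(V^\sigma)\le\mathcal X(T)+\sup_{\tau\ge T}\big[\mM_\tau-\mM_T-\kappa(\tau-T)/8\big].
\]
By \eqref{moments}, $\E\mathcal X(T)\le C$ and $\E(\mM_\tau-\mM_T)^2\le C(\tau-T)$. We apply Doob's inequality on the ranges $\tau-T\le\mu$ and $2^i\mu\le\tau-T\le2^{i+1}\mu$, $i\ge0$. It shows that the supremum exceeds $\mu/2$ with probability at most
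\[
\frac{C\mu}{\mu^2}+\sum_{i\ge0}\frac{C2^{i+1}\mu}{(2^i\mu)^2}\le\frac C\mu.
\]
Markov's inequality for $\mathcal X(T)$ completes the proof.
\end{proof}

\subsection{Nudging and change of measure}

Fix $\tau_1$, a number $\mu\ge0$, and $N$ such that $b_*=\min_{k\le N}|b_k|>0$. For $\varrho>0$, let
\[
\fc(\varrho)=2N^2b_*^{-2}\kappa^{-1}e^{2\mu}\varrho^2.
\]

\begin{lem}\label{nudge}
Let $U$ be a Leray solution on an interval containing $[T,\tau_1]$, with $T$ admissible. Let $Y$ be an $\mF_T$-measurable random element of $\mV$, and let $\varrho>0$. There are an adapted process $\tV$, defined on $[T,\tau_1]$ up to a possible blow-up time, and a probability measure $\Q=D\,\P$ equivalent to $\P$, such that:
\begin{enumerate}[(i)]
\item $\E[D\,|\,\mF_T]=1$ and $\E[D^2\,|\,\mF_T]\le e^{\fc(\varrho)}$;
\item under $\Q$, the conditional law of $\tV$ given $\mF_T$ is the law of $V^{T,y}$ at $y=Y$;
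\item almost surely on the event $\{\|U(T)-Y\|\le\varrho,\ \Theta_T(\tV)\le\mu\}$,
\[
\|U(\tau)-\tV(\tau)\|\le\varrho\,e^{\mu-\kappa(\tau-T)/2}\quad\forall\tau\in[T,\tau_1].
\]
\end{enumerate}
\end{lem}

\begin{proof}
Starting from $\tV(T)=Y$, solve
\[
\rd\tV+[\mL\tV+\Lambda^\alpha\tV+B(\tV,\tV)]\,\rd\tau=\big[F+N\Pi_N(U-\tV)\big]\rd\tau+\sum_kb_ke_k\,\rd\beta_k.
\]
The feedback has finite rank and $\Pi_NU$ is continuous, so the local theory applies. Let $\vartheta_k=Nb_k^{-1}(U-\tV,e_k)$ for $k\le N$, and $\vartheta_k=0$ for $k>N$. Let $\zeta$ be the minimum of $\tau_1$, the blow-up time, and the time at which $\int_T^\tau|\vartheta|^2$ reaches $\fc(\varrho)$. After $\zeta$, switch the feedback off and set $\vartheta=0$.

Then $\tV$ is the maximal solution of \eqref{sim} driven by $\beta_k+\int_T^\cdot\vartheta_k$. By Girsanov's theorem, these are Brownian motions under $\Q=D\,\P$, where
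\[
D=\exp\Big(-\sum_k\int_T^{\zeta}\vartheta_k\,\rd\beta_k-\frac12\int_T^{\zeta}|\vartheta|^2\Big).
\]
This gives (ii), and (i) follows from $\int_T^\zeta|\vartheta|^2\le\fc(\varrho)$.

Let $\delta=U-\tV$. By \eqref{gamma} and $\|\nabla A\|_\infty\le\kappa/4$, Lemma \ref{relative} applies in physical variables with $\lambda=t^{-1}(\kappa/4+\gamma_N(\tV-A))$. Dividing by $t^\kappa$, we obtain
\[
\|\delta(\tau)\|\le\|\delta(T)\|\exp\Big(-\frac{3\kappa}4(\tau-T)+\int_T^\tau\gamma_N(\tV-A)\Big),\qquad\tau<\zeta.
\]
On the event in (iii), this is the asserted bound for $\tau<\zeta$. It implies $\int_T^\zeta|\vartheta|^2\le\fc(\varrho)/2$. There is no blow-up on that event, so $\zeta=\tau_1$. The bound at $\tau_1$ follows by weak continuity.
\end{proof}

\section{Study of the Laws of Leray Solutions}

In this section we compare an arbitrary Leray solution with a smooth one, and deduce the main results.

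\subsection{Comparison with smooth solutions}

Fix $\tau_0<\tau_1$. A \emph{test functional} is a map $\Phi:C_w([\tau_0,\tau_1];H)\to[-1,1]$, measurable for the $\sigma$-algebra generated by the evaluations, such that
\[
|\Phi(U)-\Phi(U')|\le\sup_{\tau_0\le\tau\le\tau_1}\|U(\tau)-U'(\tau)\|.
\]
We put $\Phi=0$ on solutions that blow up by time $\tau_1$.

\begin{prop}\label{compare}
Let $\eps\in(0,1)$, $\mu\ge0$ and $K_0>0$, and let $N$ be such that $b_*>0$. There is $J=J(\kappa,\eps,\mu,K_0,N,b_*)$ with the following property. Let $\sigma\le\tau_0-J$. Let $U$ be a Leray solution and $V$ a smooth solution on $[\sigma,\tau_1]$, possibly on different probability spaces. Assume that
\begin{gather}
\E\|U(\tau)-A(\tau)\|^2+\E\|V(\tau)-A(\tau)\|^2\le K_0\quad\forall\tau\in[\sigma,\tau_0],\label{hyp1}\\
\frac1{\tau_0-\sigma}\int_\sigma^{\tau_0}\P(\Theta_T(V)>\mu)\,\rd T\le\eps^2.\label{hyp2}
\end{gather}
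Then $|\E\Phi(U)-\E\Phi(V)|\le50\eps$ for every test functional $\Phi$.
\end{prop}

\begin{proof}
We work on the product of the two spaces, with the product filtration. For $T\le\tau_0$ and $y\in\mV$, set
\[
\psi_T(y)=\E\Phi(V^{T,y}),\qquad\fp_T(y)=\P(\Theta_T(V^{T,y})>\mu),
\]
and consider the martingales
\[
m_T=\E[\Phi(U)\,|\,\mF_T],\qquad n_T=\E[\Phi(V)\,|\,\mF_T].
\]
By uniqueness of smooth solutions, $n_T=\psi_T(V(T))$ and $\P(\Theta_T(V)>\mu\,|\,\mF_T)=\fp_T(V(T))$. We shall find a time $T$ at which $m_T$ and $n_T$ are close.

\emph{Step 1: nearby states.} Choose $\varrho>0$ so that $\varrho e^\mu+(e^{\fc(\varrho)}-1)^{1/2}\le\eps$. We claim that, for admissible $T\le\tau_0$ and every $\mF_T$-measurable random element $Y$ of $\mV$,
\begin{equation}\label{near}
|m_T-\psi_T(Y)|\le\eps+2\fp_T(Y)\quad\text{a.s. on }\{\|U(T)-Y\|\le\varrho\}.
\end{equation}
Take $\tV$ and $\Q$ from Lemma \ref{nudge}. By (i), $m_T$ differs from $\E_\Q[\Phi(U)\,|\,\mF_T]$ by at most $(e^{\fc(\varrho)}-1)^{1/2}$. By (ii), $\psi_T(Y)=\E_\Q[\Phi(\tV)\,|\,\mF_T]$. By (ii) and (iii), these two $\Q$-expectations differ by at most $\varrho e^\mu+2\fp_T(Y)$ on the event in question. This proves \eqref{near}.

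\emph{Step 2: states at bounded distance.} Let $M=(2K_0/\eps)^{1/2}$ and $\fc=\fc(M)$. Choose $L\ge1$ with $Me^{\mu-\kappa L/2}\le\varrho$. Suppose that $T$ and $T'=T+L$ are admissible and lie in $[\sigma,\tau_0]$. Define
\[
\Delta_1=\E[(m_{T'}-m_T)^2\,|\,\mF_T],\qquad\Delta_2=\E[(n_{T'}-n_T)^2\,|\,\mF_T].
\]
Let $\Gamma_T\in\mF_T$ be the event on which
\begin{gather*}
\|U(T)-V(T)\|\le M,\qquad\fp_T(V(T))\le\tfrac15,\qquad\E[\fp_{T'}(V(T'))\,|\,\mF_T]\le\tfrac\eps5,\\
\Delta_1+\Delta_2\le\eps^2e^{-\fc}/25.
\end{gather*}
We claim that
\begin{equation}\label{far}
|m_T-n_T|\le5\eps\quad\text{a.s. on }\Gamma_T.
\end{equation}

Apply Lemma \ref{nudge} at time $T$, with $Y=V(T)$ and with $M$ in place of $\varrho$. Given $\mF_T$, the process $\tV$ has under $\Q$ the law that $V$ has under $\P$. In particular, it does not blow up. On $\Gamma_T$, each of the events
\begin{gather*}
\{\Theta_T(\tV)>\mu\},\qquad\{\fp_{T'}(\tV(T'))>\eps\},\\
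\{|\psi_{T'}(\tV(T'))-n_T|>\eps\},\qquad\{|m_{T'}-m_T|>\eps\}
\end{gather*}
has $\Q$-probability at most $1/5$, conditionally on $\mF_T$. For the first three, this follows from the equality of conditional laws and Markov's inequality. For the fourth, Lemma \ref{nudge}(i) and the Cauchy-Schwarz inequality give the bound $e^{\fc/2}(\Delta_1/\eps^2)^{1/2}\le1/5$.

On $\Gamma_T$, outside these four events, Lemma \ref{nudge}(iii) gives $\|U(T')-\tV(T')\|\le\varrho$. Inequality \eqref{near} at time $T'$, with $Y=\tV(T')$, holds $\Q$-almost surely because $\Q$ is equivalent to $\P$. It gives $|m_{T'}-\psi_{T'}(\tV(T'))|\le3\eps$, and hence $|m_T-n_T|\le5\eps$. So, on $\Gamma_T$, the event $\{|m_T-n_T|\le5\eps\}$ has conditional $\Q$-probability at least $1/5$. This event belongs to $\mF_T$, so its conditional probability is its indicator function. This proves \eqref{far}.

\emph{Step 3: choice of $T$.} By \eqref{hyp1} and Markov's inequality,
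\[
\P(\Gamma_T^c)\le\eps+5\P(\Theta_T(V)>\mu)+\frac5\eps\P(\Theta_{T+L}(V)>\mu)+\frac{25e^{\fc}}{\eps^2}\E(\Delta_1+\Delta_2).
\]
Since $m$ is a martingale bounded by one,
\[
\int_\sigma^{\tau_0-L}\E\Delta_1\,\rd T=\int_\sigma^{\tau_0-L}\big(\E m_{T+L}^2-\E m_T^2\big)\,\rd T\le L,
\]
and the same holds for $\Delta_2$. Take $J=100e^{\fc}L/\eps^3$, so that $\tau_0-L-\sigma\ge(\tau_0-\sigma)/2$. By \eqref{hyp2}, the average of the above bound for $\P(\Gamma_T^c)$ over $T\in[\sigma,\tau_0-L]$ is at most
\[
\eps+10\eps^2+10\eps+\eps\le22\eps.
\]
For almost every $T$, both $T$ and $T+L$ are admissible. We may therefore pick such a $T$ with $\P(\Gamma_T^c)\le22\eps$. By \eqref{far},
\[
|\E\Phi(U)-\E\Phi(V)|=|\E(m_T-n_T)|\le5\eps+44\eps.\qedhere
\]
\end{proof}

\subsection{Uniqueness in law}

We can now prove our main result.

\begin{thm}\label{main}
Consider setting {\rm(I)} or {\rm(II)}, and assume {\rm(H1)} and {\rm(H2)}. There is an integer $N_0$, depending only on $d,\alpha,\{e_k\},\{\bar b_k\},\mK$ and $K$, such that the following hold whenever $|b_k|\le\bar b_k$ for all $k$ and $b_1,\dots,b_{N_0}$ are nonzero.
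\begin{enumerate}[(i)]
\item Equation \eqref{nse} has a Leray solution $u$ on $[0,\infty)$ with $u(0)=u_0$ and with paths in $C([0,\infty);H)$.
\item Every Leray solution with datum $u_0$ has the same law as $u$.
\item Let $u^n$ be any Leray solutions whose deterministic data $u_0^n\in H$ converge to $u_0$ in $H$. Then the finite-dimensional distributions of $u^n$ converge weakly to those of $u$, for the norm topology of $H$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $N=N_0$ from Proposition \ref{rate}. Fix $\tau_0<\tau_1$, $\eps$ and $K_0$, and let $\mu=C/\eps^2$. Then $V=V^\sigma$ satisfies \eqref{hyp2} for every $\sigma$. By Proposition \ref{compare}, for $\sigma\le\tau_0-J$ and every test functional,
\begin{equation}\label{key}
|\E\Phi(U)-\E\Phi(V^\sigma)|\le50\eps,
\end{equation}
provided that the pair $U$, $V^\sigma$ satisfies \eqref{hyp1}.

Let $U$ be a Leray solution with datum $u_0$. By Lemma \ref{apriori} and \eqref{moments}, condition \eqref{hyp1} holds with $K_0$ independent of $\sigma$. Hence
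\[
\E\Phi(U)=\lim_{\sigma\to-\infty}\E\Phi(V^\sigma).
\]
Every bounded Lipschitz function of finitely many values $U(\tau)$ is a multiple of a test functional. So all such solutions have the same law, which gives (ii) once (i) is known.

For (iii), enlarge $K_0$ by a fixed factor and fix $\sigma\le\tau_0-J$. For large $n$ we have $e^{-\kappa\sigma}\|u_0^n-u_0\|\le1$, so Lemma \ref{apriori} gives \eqref{hyp1} for $U^n$. Applying \eqref{key} to $U^n$ and to $U$, we get $|\E\Phi(U^n)-\E\Phi(U)|\le100\eps$.

It remains to prove (i). A $1$-Lipschitz function on $C([\tau_0,\tau_1];H)$ bounded by one extends to a test functional, by McShane's formula over a countable dense set. Thus \eqref{key}, with $U=V^{\sigma'}$ and $\sigma'\le\sigma$, shows that the laws of $V^\sigma$ on this space are Cauchy in the bounded Lipschitz metric as $\sigma\to-\infty$. Define $v^\sigma(0)=u_0$ and
\[
v^\sigma(t)=a(t)\ \text{ for }0<t\le e^\sigma,\qquad v^\sigma(t)=S_tV^\sigma(\log t)\ \text{ for }t\ge e^\sigma.
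\]
These paths are continuous in $H$, since $\|a(t)-u_0\|\le Ct^\kappa$. By \eqref{E}, \eqref{moments} and Doob's inequality, the supremum of $\|V^\sigma-A\|^2$ over any unit interval has expectation at most $C$. Summing over such intervals,
\[
\E\sup_{0<t\le t_0}\|v^\sigma(t)-a(t)\|^2\le Ct_0^{2\kappa}.
\]
Consequently, the laws of $v^\sigma$ converge on $C([0,\infty);H)$.

By Skorokhod's theorem we may assume that, along a subsequence, $v^\sigma$ and its driving Brownian motions converge almost surely, locally uniformly, to $u$ and $\{W_k\}$. The $W_k$ are Brownian motions for the filtration generated by $(u,\{W_k\})$. On each $[s,t]\subset(0,\infty)$ we can pass to the limit in \eqref{nse}, because the drift is continuous from $H$ to $H^{-3}$. In the energy equality for $v^\sigma$, the norms converge and the stochastic integrals converge in probability. Fatou's lemma then gives \eqref{energy} for all $0<s<t$. Finally we let $s\to0$, using the continuity of $u$ and the integrability of $\|f\|$ and $\sum_k\|g_k\|^2$.
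\end{proof}

\begin{rmk}
One may take $b_k=\eps\bar b_k$ for $k\le N_0$ and $b_k=0$ otherwise, with $\eps>0$ as small as one likes. The choice $b_k=\eps\bar b_k$ for all $k$ gives a single noise that works for all forces and data satisfying (H1) and (H2).
\end{rmk}

\begin{rmk}
The theorem is false for $b=0$. Indeed, \cite{ABC} provides a smooth, compactly supported profile $\bar F$, independent of $\tau$, with two axisymmetric swirl-free Leray solutions starting from rest. They are smooth for $t>0$ and satisfy the energy equality. The Leray projection of $\bar F$ satisfies (H1).

No deterministic perturbation of the same class can replace the noise. If $F'$ satisfies (H1), then so does $F=\bar F-F'$ after projection, and the perturbed profile $F+F'$ again has two solutions.

Hypothesis (H2) holds for the smooth truncations of $(-1)$-homogeneous fields, which is the type of datum used in \cite{JS,IJP,CIJP}. In setting (II), deterministic non-uniqueness at the scaling considered here is proved in \cite{MS}. The earlier example \cite{AC} has a different scaling and is not covered.
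\end{rmk}

\begin{rmk}
If $u_0=0$ and $F$ does not depend on $\tau$, rescaling maps Leray solutions to Leray solutions. By (ii), $U$ is then a stationary process, so the solution is statistically self-similar.
\end{rmk}

\subsection{Three-dimensional flows without symmetry}

The symmetry was used only in Lemma \ref{lyap}. Without it, we obtain the following conditional statement.

\begin{thm}\label{second}
Consider setting {\rm(III)}. Assume {\rm(H1)}, {\rm(H2)}, and $b_k\ne0$ for all $k$. Suppose that there is a Leray solution $v$ on $[0,t_1]$, with datum $u_0$, which is smooth on $(0,t_1]$ and satisfies
\begin{equation}\label{typeI}
\sup_{0<t\le t_1}\E\big(t^{1/4}\|\nabla v(t)\|\big)^6<\infty.
\end{equation}
Then every Leray solution with datum $u_0$ has the same law as $v$ on $[0,t_1]$.
\end{thm}

\begin{proof}
Let $\tau_1=\log t_1$ and $Z=V-A$. In this proof, constants may depend on the bound \eqref{typeI}. By that bound and Lemma \ref{apriori},
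\[
\E\big(\|Z(\tau)\|^2+\|\nabla Z(\tau)\|^6\big)\le C\quad\forall\tau\le\tau_1.
\]
We have $\|Z\|_3^3\le C(\|Z\|^2+\|\nabla Z\|^6)$. Taking expectations in \eqref{T} and integrating from $-\infty$ therefore gives $\E\mT_R\le C\eps_R$. Here $p=2$ and $q=4$. By Lemma \ref{static} and H\"older's inequality, for $N=N(M,\eta,R)$,
\[
\E\gamma_N(Z)\le\eta+C\big[\P(\|Z\|+\|\nabla Z\|>M)+\P(\mT_R>\eta')\big]^{1/3}.
\]
Choosing $\eta$ small, then $M$ large, and then $R$ large, we see that
\[
\sup_{\tau\le\tau_1}\E\gamma_N(Z(\tau))\to0\quad\text{as }N\to\infty.
\]

Given $\eps$, fix $N$ so that this supremum is at most $\kappa\eps^2/8$. By the one-sided maximal inequality, the set of $T\in[\sigma,\tau_1]$ with $\Theta_T(V)>0$ has measure at most $\frac4\kappa\int_\sigma^{\tau_1}\gamma_N(Z)$. Hence \eqref{hyp2} holds with $\mu=0$ as soon as $\tau_1-\sigma\le2(\tau_0-\sigma)$. For any Leray solution $U$ with datum $u_0$, Lemma \ref{apriori} gives \eqref{hyp1} uniformly in $\sigma$. Proposition \ref{compare}, with $\sigma$ sufficiently negative, yields $|\E\Phi(U)-\E\Phi(V)|\le50\eps$. Since $\eps$, $\tau_0$ and $\Phi$ are arbitrary, the laws coincide.
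\end{proof}

\begin{rmk}
Both solutions in \cite{ABC} satisfy $t^{1/4}\|\nabla u(t)\|\le C$, so the deterministic analogue of Theorem \ref{second} is false. We do not know whether a solution satisfying \eqref{typeI} exists in setting (III).
\end{rmk}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{background}]
If $u_0=0$, take $a=0$. Otherwise $d/2<\alpha<d$ and $\alpha>1$. Let $a(t)=\chi_\ell*u_0$ with $\ell=Rt^{1/\alpha}$. Since $\chi$ is radial, $a(t)\in\mV$. In similarity variables, $A=\chi_R*U_0$, where $U_0=S_t^{-1}u_0$ obeys the bound in (H2) with the same $K$. In particular, $U_0\in W^{1,1}_{\rm loc}$, and
\[
\|A\|_\infty\le CR^{1-\alpha},\qquad\|\nabla A\|_\infty\le CR^{-\alpha}.
\]
Fix $R$ so that the second bound is at most $\kappa/4$.

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. If a kernel satisfies $|k|\le C\langle\xi\rangle^{1-d-\alpha}$, then splitting the convolution at $|\xi'|=|\xi|/2$ gives $|k*\nabla U_0|\le C\langle\xi\rangle^{-\alpha}$. Now
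\begin{gather*}
\nabla A=\chi_R*\nabla U_0,\qquad\Lambda^\alpha A=-\sum_j(\Lambda^{\alpha-2}\partial_j\chi_R)*\partial_jU_0,\\
\partial_\tau A+\mL A=-\frac1\alpha\sum_j(\xi_j\chi_R)*\partial_jU_0.
\end{gather*}
The last identity follows from $\ell\,\partial_\ell\chi_\ell=-\nabla\cdot(x\chi_\ell)$. All these kernels, and their derivatives, obey the above bound. For $\Lambda^{\alpha-2}\partial_j\chi_R$, this is because its Fourier transform is a Schwartz function times a homogeneous symbol of degree $\alpha-1>0$.

Hence these three fields, the field $A\cdot\nabla A$, and their gradients are bounded by $C\langle\xi\rangle^{-\alpha}$, which belongs to $L^2\cap L^p$. By Rellich's theorem they range in a fixed compact subset of $L^2$. This gives the stated bounds on $A$ and, together with (H1), the compactness of the range of $G$.

Finally, $|A-U_0|\le C|\xi|^{-\alpha}$ for $|\xi|\ge2R$, and $|A-U_0|\le C|\xi|^{1-\alpha}$ for $|\xi|\le2R$. Since $2\alpha-2<d<2\alpha$, it follows that $\|A-U_0\|\le C$.
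\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math. 196 (2022), 415--455.
\bibitem{AC} D. Albritton and M. Colombo, \emph{Non-uniqueness of Leray solutions to the hypodissipative Navier-Stokes equations in two dimensions}, arXiv:2209.08713.
\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi, \emph{Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. 24 (2014), 277--304.
\bibitem{BJLZ} E. Bru\'e, R. Jin, Y. Li and D. Zhang, \emph{Non-uniqueness in law of Leray solutions to 3D forced stochastic Navier-Stokes equations}, arXiv:2309.09753.
\bibitem{BKS} O. Butkovsky, A. Kulik and M. Scheutzow, \emph{Generalized couplings and ergodic rates for SPDEs and other Markov models}, arXiv:1806.00395.
\bibitem{BM} O. Butkovsky and L. Mytnik, \emph{Weak uniqueness for singular stochastic equations}, arXiv:2405.13780.
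\bibitem{CIJP} M. Cadiot, A. D. Ionescu, H. Jia and S. Palasek, \emph{On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, II}, arXiv:2611.27984.
\bibitem{Ch} W. Chen, \emph{Regularizing the Navier-Stokes equations via additive type noise plus small linear multiplicative noise}, arXiv:2610.38018.
\bibitem{CM} M. Coghi and M. Maurelli, \emph{Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity}, preprint (2023).
\bibitem{CGV} P. Constantin, N. Glatt-Holtz and V. Vicol, \emph{Unique ergodicity for fractionally dissipated, stochastically forced 2D Euler equations}, Comm. Math. Phys. 330 (2014), 819--857.
\bibitem{CC} A. C\'ordoba and D. C\'ordoba, \emph{A maximum principle applied to quasi-geostrophic equations}, Comm. Math. Phys. 249 (2004), 511--528.
\bibitem{DD} G. Da Prato and A. Debussche, \emph{Ergodicity for the 3D stochastic Navier-Stokes equations}, J. Math. Pures Appl. 82 (2003), 877--947.
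\bibitem{Fl} F. Flandoli, \emph{Random Perturbation of PDEs and Fluid Dynamic Models}, Lecture Notes in Math. 2015, Springer, 2011.
\bibitem{FL} F. Flandoli and D. Luo, \emph{High mode transport noise improves vorticity blow-up control in 3D Navier-Stokes equations}, Probab. Theory Related Fields 180 (2021), 309--363.
\bibitem{FR} F. Flandoli and M. Romito, \emph{Markov selections for the 3D stochastic Navier-Stokes equations}, Probab. Theory Related Fields 140 (2008), 407--458.
\bibitem{FP} C. Foias and G. Prodi, \emph{Sur le comportement global des solutions non-stationnaires des \'equations de Navier-Stokes en dimension 2}, Rend. Sem. Mat. Univ. Padova 39 (1967), 1--34.
\bibitem{GL} L. Galeati and D. Luo, \emph{Weak well-posedness by transport noise for a class of 2D fluid dynamics equations}, arXiv:2305.08761.
\bibitem{GMR} N. Glatt-Holtz, J. C. Mattingly and G. Richards, \emph{On unique ergodicity in nonlinear stochastic partial differential equations}, arXiv:1512.04126.
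\bibitem{Ha} M. Hairer, \emph{Exponential mixing properties of stochastic PDEs through asymptotic coupling}, Probab. Theory Related Fields 124 (2002), 345--380.
\bibitem{HZZ} M. Hofmanov\'a, R. Zhu and X. Zhu, \emph{Non-uniqueness of Leray-Hopf solutions for stochastic forced Navier-Stokes equations}, arXiv:2309.03668.
\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, \emph{Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.
\bibitem{IJP} A. D. Ionescu, H. Jia and S. Palasek, \emph{On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, I}, arXiv:2606.07501.
\bibitem{JS} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.
\bibitem{KS} A. Kulik and M. Scheutzow, \emph{Well-posedness, stability, and sensitivities for stochastic delay equations: a generalized coupling approach}, arXiv:1808.06050.
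\bibitem{La} O. A. Ladyzhenskaya, \emph{Unique global solvability of the three-dimensional Cauchy problem for the Navier-Stokes equations in the presence of axial symmetry}, Zap. Nauchn. Sem. LOMI 7 (1968), 155--177.
\bibitem{MM} A. A. Mailybaev and L. Moriconi, \emph{Renormalization-group perspective on spontaneous stochasticity}, arXiv:2602.24221.
\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.
\bibitem{MS} F. Mengual and M. Solera, \emph{Sharp nonuniqueness for the forced 2D Navier-Stokes and dissipative SQG equations}, arXiv:2601.00331.
\bibitem{NZ} V. Nersesyan and M. Zhao, \emph{Polynomial mixing for the white-forced Navier-Stokes system in the whole space}, arXiv:2410.15727.
\bibitem{UY} M. R. Ukhovskii and V. I. Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech. 32 (1968), 52--61.
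\end{thebibliography}

\end{document}
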